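# Undecidability of the three-body problem and decidability of the two-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study reachability for Newton's equations of gravitation: given two sets of states described by polynomial inequalities with integer coefficients, does some solution lead from the first to the second? We prove that no algorithm answers this question for three bodies in space, even if both sets are open and the travel time is prescribed. Using a recent theorem of Sun and Xie on Diophantine equations in four unknowns, we also show that reachability is undecidable for each fixed triple of positive rational masses. For two bodies, in contrast, reachability is decidable. Three is therefore the least number of bodies for which the problem is unsolvable.

## 1. Introduction

This paper concerns what an algorithm can find out about the solutions of

$$\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_i\in\mathbb R^3,\quad m_i>0. \tag{1}$$

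A *state* lists the masses, the pairwise distinct positions, and the velocities. A set of states $B$ is *reachable* from a set $A$ if some collision-free solution on an interval $[0,T]$ starts in $A$ and ends in $B$. The *reachability problem* asks whether this happens, given descriptions of $A$ and $B$ by polynomial inequalities with integer coefficients.

An instance is thus a finite object. This matters because a chaotic system can read off the digits of a real initial condition, and those digits may already contain a whole computation (see the discussion in [MiR25]). No information can be hidden in this way here.

Three-body motion has long been known to be chaotic [Ale81]. Moore [Moo90] showed that specially designed mechanical systems have the stronger property of undecidability, and Wolfram [Wol02, p. 1138] conjectured that, with suitable definitions, the three-body problem has it too. The computational power of the $n$-body problem is listed as an open problem in [CMP24, GMP25].

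The known lower bounds concern running time. Reif and Tate [RT93] proved PSPACE-hardness for a growing number of charged particles. Vasiliev and Pavlov [VP17] gave a lower bound for three bodies whose initial data are supplied by an oracle. The closest result to ours is that of Doron-Arad and Mossel [DM26], who proved that predicting three bodies from rational data is PSPACE-hard, with mass ratios that degenerate as the input grows. Their prediction problem is solvable in principle. We show that reachability is not. The precise version of our first theorem is in Section 4.

**Theorem A.** *Fix any three positive rational masses, for instance equal ones. The reachability problem for these three bodies is undecidable, even for open sets.*

Theorem A uses one recent preprint result, the four-unknown theorem of Sun and Xie recalled in Section 2. If the masses may vary within the sets, the classical solution of Hilbert's tenth problem is enough. We prove this version first, in Section 3, by an independent construction.

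**Theorem B.** *The reachability problem for three bodies is undecidable, even for open sets and even if the travel time is required to be $1$.*

Section 5 shows that the third body is needed.

**Theorem C.** *The reachability problem for two bodies is decidable.*

Periodic motion can test whether a number is an integer, an idea going back to Richardson [Ric68]. The difficulty is that three bodies have few independent periods and their motion is not known explicitly. For Theorem B we obtain arbitrarily many such tests from successive encounters of a comet with a planet. For Theorem A we use all five frequencies of a hierarchical triple.

Both theorems concern the existence of a solution between two sets. They do not give a step-by-step simulation of a Turing machine. The decidability of escape from one given rational state is also not settled here.

## 2. Preliminaries

### 2.1. Semialgebraic and Diophantine sets

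A set is *semialgebraic* if it is a Boolean combination of polynomial inequalities with integer coefficients. A function is semialgebraic if its graph is. By Tarski's theorem, any first-order definition over the ordered field $\mathbb R$ can be converted effectively into this form. We write $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$.

Let $W$ be a recursively enumerable (r.e.) set of positive integers. We use the following results.

- **(D1)** There is an integer polynomial $P$ such that $p\in W$ if and only if $P(p,x)=0$ for some $x\in\mathbb Z^r$ [Mat93].
- **(D2)** There is such a representation with $x\in\mathbb N^4$ [SX26]. This is used only for Theorem A.
- **(D3)** Sentences $\exists x\,[(x,\cos x,\sin x)\in S]$ with $S$ semialgebraic are decidable [CX23]. So are sentences $\exists x\,[(x,\exp x)\in S]$ [AMW08].

For open $A$ and $B$, reachability has a witness with rational initial state and rational time. Such a witness can be verified, because solutions are computable on their maximal intervals [GZB09]. Our reductions therefore show that reachability between open sets is r.e.-complete.

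### 2.2. Kepler motion

For $r\ne0$ and $v$ in $\mathbb R^3$, put

$$\rho=|r|,\quad \sigma=r\cdot v,\quad E=\tfrac12|v|^2-1/\rho,\quad L=r\times v,\quad K=v\times L-r/\rho .$$

Then

$$L\cdot r=0,\quad \rho+K\cdot r=|L|^2,\quad |L|^2v=L\times(K+r/\rho),\quad \sigma^2=2\rho+2E\rho^2-|L|^2. \tag{2}$$

If $E<0$, the semi-major axis is $\alpha=-1/(2E)$ and the eccentricity is $e=|K|=(1-|L|^2/\alpha)^{1/2}$. The number

$$Z=1-\rho/\alpha+i\sigma/\sqrt\alpha$$

has modulus $e$. Its argument $\xi$ is the eccentric anomaly, and $\ell=\xi-e\sin\xi$ is the mean anomaly. If $|\xi|\le\pi$ and $e\ge1/2$, then

$$|\xi|^3/\pi^2\le|\ell|\le|\xi|\le C\sqrt{\rho/\alpha}. \tag{3}$$

**Lemma 2.1.** *Let $\dot r=v+h$ and $\dot v=-r/\rho^3+g$, with $\alpha\ge1$, $\rho\ge1/4$, $|L|\le2$ and $e\ge1/2$. Put $F=\rho|g|+\rho^{-1/2}|h|$. Then*

$$|\dot L|+|\dot K|=O(F),\qquad \dot E=O(\rho^{-3/2}F),\qquad \dot\ell=\alpha^{-3/2}+O(\sqrt\alpha\,F),$$

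$$\dot\sigma=\frac1\rho-\frac1\alpha+O(F),\qquad \frac d{dt}\frac\sigma{\sqrt\rho}=\frac{|L|^2}{2\rho^{5/2}}-\frac1{2\alpha\sqrt\rho}+O(F). \tag{4}$$

*Proof.* The main terms are the derivatives for $g=h=0$. The perturbation adds $h\times v+r\times g$ to $\dot L$, adds $v\cdot g+r\cdot h/\rho^3$ to $\dot E$, adds $h\cdot v+r\cdot g$ to $\dot\sigma$, and adds $O(|h|)$ to $\dot\rho$. Also $\dot K=g\times L+v\times\dot L+O(|h|/\rho)$. The added term in $\dot Z$ is

$$O\big(|h|/\alpha+\rho|\dot E|+F/\sqrt\alpha+|\sigma|\sqrt\alpha\,|\dot E|\big).$$

All the bounds now follow from $|v|^2\le2/\rho$, $\sigma^2\le2\rho$ and $\rho\le2\alpha$. ∎

## 3. Proof of Theorem B – undecidability when the masses vary

We call bodies $0,1,2$ the sun, the planet and the comet. At each return to the sun, the comet can gain only a limited amount of energy from the planet. To gain nearly the maximum over several returns, it must meet the planet every time. Each of its periods must then be nearly a whole number of planetary years. These conditions force the digits of a certain number to be small, and the digits serve as Diophantine unknowns.

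The geometry is that of Öpik's theory of encounters and resonant returns [VMGC03]. Chains of near collisions are constructed rigorously in [BM00, BN13], and mutual deflections of two light bodies also drive the reduction in [DM26]. We need bounds valid for every solution in an explicit set, so we prove our estimates directly.

### 3.1. Controlling a sequence of encounters

Let the total mass be $1$, with $m_1=\mu$ and $m_2=\nu$. Put

$$r_i=q_i-q_0,\qquad d=r_2-r_1,\qquad \Delta=|d|,\qquad v_1=\dot r_1,\qquad v_2=\dot r_2-\mu\dot r_1 .$$

By (1), each pair $(r_i,v_i)$ satisfies the equations of Lemma 2.1, with $h_1=0$, $h_2=\mu v_1$ and

$$g_1=\nu\Big(\frac{r_1}{\rho_1^3}-\frac{r_2}{\rho_2^3}+\frac d{\Delta^3}\Big),\qquad g_2=\mu\Big(\frac{r_2}{\rho_2^3}-\frac d{\Delta^3}-g_1\Big).$$

Fix an integer $k\ge4$ and put $J=k+1$. In this subsection the positive constants $c,C$ and the implied constants depend only on $k$. For large real $n$ and $n^k/2\le X\le2n^k$, set

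$$\varepsilon=n^{-k},\qquad b=\varepsilon^{12},\qquad a=b^{-4},\qquad \kappa=\frac2{naX^{2/3}} .$$

Time in *years* is $s=t/(2\pi a^{3/2})$. The *phases* are continuous lifts $\varphi_i=\ell_i/2\pi$, and the comet's period in years is $Y=(\alpha_2/a)^{3/2}$. Up to an additive constant, $E_2/\kappa$ equals

$$\mathcal E(Y)=\frac n4\Big(1-(X/Y)^{2/3}\Big).$$

Thus $\mathcal E(\tau_j)=j$ for

$$\tau_j=X(1-4j/n)^{-3/2}.$$

When $\mathcal E(Y)=O(1)$, we have

$$Y=X(1+O(1/n)),\qquad \mathcal E'(Y)=\frac n{6X}(1+O(1/n)). \tag{5}$$

Both orbits will be close to the parabolas given by

$$L_1^*=(0,0,\sqrt2),\quad K_1^*=(1,0,0),\qquad L_2^*=\big(0,-(1+\sqrt2\,b)^{1/2},0\big),\quad K_2^*=(0,0,-1).$$

They nearly meet at $o=(1,0,0)$, with velocities close to $V_1=(0,\sqrt2,0)$ and $V_2=(1,0,1)$. Put $U=V_2-V_1$. The vectors $U/2$, $N=(1,0,-1)/\sqrt2$ and $N'=(1,\sqrt2,1)/2$ are orthonormal.

Call a state *admissible* if $E_1,E_2<0$, $\nu<a^{-10}$, $\rho_1<2$, and each of

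$$|\mu/(2\kappa b)-1|,\quad |\alpha_1/a-1|,\quad |Y-X|,\quad |L_i-L_i^*|,\quad |K_i-K_i^*|$$

is less than $b^2$. By (3) we may take $\varphi_1(0)=O(a^{-1/2})$.

**Proposition 3.1.** *A solution with admissible initial state and $-1/n<\varphi_2(0)<-\varepsilon/4$ exists for $(J+\frac12)X$ years. There are times $s_j=jX+O(X/n)$ with $\varphi_2(s_j)=j$ for $0\le j\le J$. Put $s_{-1}=0$, $s_{J+1}=(J+\frac12)X$, $Y_j=Y(s_j)$ and $\delta_j=\mathcal E(Y_{j+1})-\mathcal E(Y_j)$. Then:*

1. *The phase $\varphi_1$ is strictly increasing, and $\varphi_1(s)=s+O(\varepsilon^3)$.*
2. *For $0\le j\le J+1$ and $s,s'\in[s_{j-1},s_j]$,*
$$Y_j\,(\varphi_2(s')-\varphi_2(s))=s'-s+O(\varepsilon^3).$$
*Also $Y_0=X+O(\varepsilon^3)$, and $Y(s)=Y_{J+1}+O(\varepsilon^3)$ on $[s_J+1,s_{J+1}]$.*
3. *For $0\le j\le J$ we have $|\delta_j|\le1+O(\varepsilon^4)$. If $\|s_j\|\ge\varepsilon^2$, then $\delta_j=O(\varepsilon^4)$.*
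4. *If $\Delta\le2b$ and $N'\cdot d=-b+O(b^2)$ at some time within $X/100$ years of $jX$, then $\delta_j=1+O(\varepsilon^4)$.*

*Proof.* Consider an initial time interval of at most $(J+\frac12)X$ years on which

$$|L_i-L_i^*|,\ |K_i-K_i^*|,\ |\alpha_1/a-1|\le2b^2,\qquad |Y/X-1|\le n^{-1/2},\qquad \int F_2\,dt\le\sqrt{b/a}. \tag{6}$$

Lemma 2.1 applies there. We first show that these bounds improve themselves.

*Geometry.* Write $r_i=(x_i,y_i,z_i)$. From (2),

$$\begin{aligned}z_1&=O(b^2\rho_1),&\quad \rho_1+x_1&=2+O(b^2\rho_1),\\ y_2&=O(b^2\rho_2),&\quad \rho_2-z_2&=1+\sqrt2\,b+O(b^2\rho_2).\end{aligned} \tag{7}$$

Corresponding coordinates of $r_1$ and $r_2$ differ by at most $\Delta$. Hence $\rho_i=1+O(\Delta+b\rho_1+b\rho_2)$. This gives $\rho_i\le C(1+\Delta)$, and then $r_i=o+O(\Delta+b)$.

When $\Delta$ is small, $\rho_i=x_i+O((\Delta+b)^2)$, so (7) gives $N\cdot d=b+O((\Delta+b)^2)$. This excludes $\Delta<b/2$. Using also the formula for $v$ in (2), we obtain

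$$\Delta\ge b/2,\qquad \rho_i\le C(1+\Delta),\qquad |r_i-o|+|v_i-V_i|\le C\Delta,\qquad N\cdot d=b+O(\Delta^2). \tag{8}$$

It follows that

$$F_1\le a^{-8},\qquad F_2\le C\mu\Big(\frac1{\rho_1}+\frac1{\rho_2}+\frac{\rho_2}{\Delta^2}\Big)\le\frac{Cb}{\rho_2}. \tag{9}$$

The last inequality uses $\mu\alpha_2=O(b)$ and $\rho_2/\Delta=O(1/b)$. The elapsed time $t$ is less than $a^2$. Lemma 2.1 therefore improves the planet's bounds in (6) and proves item 1. For the comet it gives

$$\varphi_2(s')-\varphi_2(s)=\int_s^{s'}\frac{ds}Y+O(\varepsilon^5). \tag{10}$$

In particular, $\varphi_2(s)=s/X+O(n^{-1/2})$.

*Passages near the sun.* By (3), $\rho_2\le\alpha_2/2$ in each window $|s-jX|\le X/100$, and $\rho_2\ge c\alpha_2$ outside the windows. Within a window, (2), (4) and (9) give

$$\dot\sigma_2\ge1/(3\rho_2),\qquad \sigma_2^2\ge\tfrac32\rho_2-2.$$

Across a complete window, $\sigma_2$ thus increases from a large negative value to a large positive one. For $j=0$ this uses the hypothesis on $\varphi_2(0)$.

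Let $I_j$ be the interval of times $t$ in the $j$th window with $0\le\sigma_2\le2$. Let $s_j$ be the year in which it begins, so that $\varphi_2(s_j)=j$. On $I_j$ we have $\rho_2\le4$ and $\dot\sigma_2\ge1/12$. Outside these intervals, (8) gives $\Delta\ge c$, hence $\Delta\ge c\rho_2$ and

$$F_2\le C\mu(\rho_1^{-1}+\rho_2^{-1}).$$

Let $\Delta_0=\Delta(t_0)$ be the minimum of $\Delta$ on $I_j$. Since $|\sigma_2-1|\le C\Delta$ on $I_j$, we have $|t-t_0|\le12|\sigma_2(t)-\sigma_2(t_0)|\le C\Delta(t)$. Velocities are bounded, so

$$\Delta(t)\asymp\Delta_0+|t-t_0|\ \text{ on }I_j,\qquad \int_{I_j}F_2\,dt\le C\mu(1+1/\Delta_0). \tag{11}$$

*Closing the bounds.* Integrating the first identity in (4) gives $\int\rho_i^{-1}dt\le CX\sqrt a$. By Cauchy–Schwarz, $\int\rho_i^{-1/2}dt\le CXa$. The second identity then gives $\int\rho_i^{-5/2}dt\le CX$. Consequently

$$\int F_2\,dt\le C\mu(X\sqrt a+1/b)\le CXb/\sqrt a=o(\sqrt{b/a}).$$

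So $L_2$ and $K_2$ change by $o(b^2)$.

Outside the $I_j$ we have $|\dot E_2|\le C\mu(\rho_1^{-5/2}+\rho_2^{-5/2})$. The total variation of $E_2$ there is $O(\mu X)=O(\kappa\varepsilon^4)$. On each $I_j$ it is $O(\mu/b)=O(\kappa)$. Hence $\mathcal E(Y)=O(1)$, and every bound in (6) has been improved.

Since $\Delta\ge b/2$ and $\rho_i\ge1/4$, the solution continues, with (6), over the whole interval. By (5), $Y$ varies by $O(\varepsilon^3)$ outside the $I_j$. Each $I_j$ lasts $O(a^{-3/2})$ years. Now (10) gives item 2 and the estimate for $s_j$.

*The gain in energy.* If $\Delta_0\ge b^{2/3}$, then (11) gives $\delta_j=O(b^{1/3})=O(\varepsilon^4)$. This includes the case $\|s_j\|\ge\varepsilon^2$, since item 1 and (3) then give $\rho_1\ge ca\varepsilon^4>5$ on $I_j$.

Suppose $\Delta_0<b^{2/3}$. On $I_j$,

$$\dot E_2=-\mu\,v_2\cdot d/\Delta^3+O(\mu),\qquad \dot d=U+O(\Delta).$$

Put $d_*(t)=d(t_0)+(t-t_0)U$. By (11), $d-d_*=O(\Delta^2)$. A small fixed neighborhood of $t_0$ lies in $I_j$, because $\sigma_2(t_0)$ is close to $1$. On that neighborhood,

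$$v_2\cdot d/\Delta^3=V_2\cdot d_*/|d_*|^3+O(1/\Delta).$$

The error integrates to $O(\log(1/b))$. Outside the neighborhood, the left side contributes $O(1)$ over $I_j$, and the main term contributes $O(1)$ over $\mathbb R$.

Let $\zeta_0=N\cdot d(t_0)$ and $\zeta=N'\cdot d(t_0)$. Direct integration gives

$$\int_{\mathbb R}\frac{d_*}{|d_*|^3}\,dt=\frac{\zeta_0N+\zeta N'}{\zeta_0^2+\zeta^2}.$$

We have $V_2\cdot N=0$ and $V_2\cdot N'=1$, while $\zeta_0=b(1+O(b^{1/3}))$ by (8). Therefore

$$\delta_j=-\frac{2b\zeta}{b^2+\zeta^2}+O(\varepsilon^4).$$

This proves item 3. Under the hypothesis of item 4 we have $\zeta=-b+O(b^2)$, which proves item 4. ∎

Conversely, resonances that respect the bound on $\delta_j$ can be realized.

**Proposition 3.2.** *Let $n_0=X$, and let $n_1,\dots,n_J$ be integers with*

$$\tfrac12\le\mathcal E(n_{j+1})-\mathcal E(n_j)\le1-\varepsilon^2\qquad(0\le j<J). \tag{12}$$

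*Let $M_0\in[2,n]$ be an integer and put $M_j=M_0+n_1+\dots+n_j$. Then some solution as in Proposition 3.1 satisfies*

$$s_j=M_j+O(\varepsilon^2),\quad Y_j=n_j+O(\varepsilon^2)\quad(0\le j\le J),\qquad \delta_J=1+O(\varepsilon^4).$$

*Proof.* Take $\mu=2\kappa b$, $\nu=a^{-11}$, $\alpha_1=a$, $Y=X$, $L_i=L_i^*$ and $\varphi_1(0)=0$. Take $K_i$ to be the positive multiple of $K_i^*$ of the required length $1-O(1/a)$. Let $-X\varphi_2(0)$ range over $Q_{-1}=[M_0-1,M_0+1]$. All these states are admissible.

Let $\psi_j$ be the value of $X(\varphi_2-j)$ at the moment when $\varphi_1=M_j$. It depends continuously on the parameter. By items 1 and 2,

$$\psi_j=(1+O(1/n))(M_j-s_j)+O(\varepsilon^3). \tag{13}$$

We construct nested compact intervals $Q_j$ with $\psi_j(Q_j)=[0,2\varepsilon^2]$. The interval $Q_0$ exists because $\psi_0$ is close to $1$ and $-1$ at the two ends of $Q_{-1}$.

Suppose $Q_j$ has been found. On it, (13) and item 2 give the required estimates for $s_i$ and $Y_i$ with $i\le j$. At a parameter with $\psi_j=2\varepsilon^2$, item 3 gives $\delta_j=O(\varepsilon^4)$.

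At another parameter in $Q_j$ we have $\delta_j=1+O(\varepsilon^4)$. To see this, consider the moment when $\varphi_1=M_j$. Then $r_1=o+O(b^2)$ and $\sigma_2\ge0$. The distance $\rho_2$ is close to $1/2$ if $\psi_j=0$, and is large by (3) if $\psi_j=2\varepsilon^2$. So some parameter gives

$$\rho_2=1+\sqrt2\,b+z_*,\qquad\text{where } z_*=-b-b/\sqrt2.$$

By (7), $r_2=(\pm\rho_2,0,z_*)+O(b^2)$. The sign is $+$, since $(L_2\times K_2)\cdot r_2=|L_2|^2\sigma_2\ge0$. Hence $\Delta\le2b$ and $N'\cdot d=-b+O(b^2)$, and item 4 applies. For $j=J$ this parameter completes the proof.

For $j<J$, we have $\mathcal E(Y_{j+1})=\mathcal E(n_j)+\delta_j+O(n\varepsilon^3)$ on $Q_j$. By (5) and (12), the difference $n_{j+1}-Y_{j+1}$ exceeds $1$ at the first parameter and is below $-\varepsilon/n$ at the second. Moreover

$$M_{j+1}-s_{j+1}=n_{j+1}-Y_{j+1}+O(\varepsilon^2).$$

By (13), $\psi_{j+1}$ takes values on both sides of $[0,2\varepsilon^2]$, so $Q_{j+1}$ exists. ∎

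### 3.2. Coding a Diophantine equation in the periods

The next lemma adapts the method of Matiyasevich and Robinson [MR75], in which the value of a polynomial appears as one digit of a large number. Constants may now depend on the polynomial in (D1).

**Lemma 3.3.** *For each r.e. set $W$ there are positive integers $k\ge4$, $D$, $\beta$ and a Laurent polynomial $R(p,w,u)$ over $\mathbb Q$ with the following properties. Put*

$$n=Dw^{k-1},\qquad H=w^{1/(4\beta)},\qquad \eta=H/n,\qquad X=un^k,$$

*and assume $1\le p\le H$ and $|u-1|\le2\eta$.*

- **(a)** *One monomial of $R$ is $n^{k-2}$, and the others are $o(n^{k-2})$ as $w\to\infty$.*
- **(b)** *For every $C$ there is $w_0$ such that the following holds. If $p$ and $w\ge w_0$ are integers, $\|\tau_j\|\le C\eta$ for $1\le j\le J$, and $\|R\|\le1/(2n)$, then $p\in W$.*
- **(c)** *Let $p\in W$. For every large integer $w$ there is $u=1+O(1/n)$ with $\|R\|=o(1/n)$, together with integers $n_j=\tau_j+O(1/n)$, $0\le j\le J$, satisfying $n_0=X$ and (12). Here constants may depend on $p$.*

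*Proof.* Take $P$ from (D1), with $r\ge1$ unknowns and total degree at most $\beta\ge1$. Put $k=2+\beta(\beta+1)^r$ and $S=\{(\beta+1)^i:0\le i\le r\}$. Call the elements of $\{1,\dots,k-2\}\setminus S$ *gaps*. We have

$$\tau_j=\sum_{i\ge0}c_i\,j^iXn^{-i},\qquad c_i=(2i+1)\binom{2i}i. \tag{14}$$

Let $\Lambda$ consist of the vectors $(u_0,\dots,u_k)\in\mathbb Q^{k+1}$ for which $\sum_{i\le k}c_iu_{k-i}j^i$ is an integer for every integer $j$. Choose $D$ so that $\mathbb Z^{k+1}\subset\Lambda\subset D^{-1}\mathbb Z^{k+1}$.

Call a vector of $\Lambda$ *sparse* if $u_0=1$ and $u_l=0$ at every gap. The restrictions of sparse vectors to $S$ form a lattice $\Gamma\supset\mathbb Z^S$ of rank $r+1$. Choose a rational linear map $\lambda$ with $\lambda(\Gamma)=\mathbb Z^r$ and $\lambda(1,\dots,1)=0$, and write

$$Q(p,z)=P(p,\lambda(z))=\sum_{|\gamma|\le\beta}Q_\gamma(p)z^\gamma .$$

Then $p\in W$ exactly when $Q(p,(u_l)_{l\in S})=0$ for some sparse vector. This vector can be taken nonnegative: add one large integer to all coordinates in $S\cup\{k-1,k\}$.

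The weights $\langle\gamma\rangle=\sum_{l\in S}l\gamma_l$ are distinct and at most $k-2$. Put $\mathcal U(t)=\sum_lu_lt^l$. For a sparse vector, the coefficient of $t^{\langle\gamma\rangle}$ in $\mathcal U^\beta$ is therefore $m_\gamma\prod_{l\in S}u_l^{\gamma_l}$, where $m_\gamma>0$ is a multinomial coefficient. Let $D'$ clear the denominators of the $Q_\gamma/m_\gamma$, and define

$$R=n^{k-2}+D'(Du)^\beta\sum_\gamma\frac{Q_\gamma(p)}{m_\gamma}\,n^{\langle\gamma\rangle-1}+Du\sum_{l\text{ gap}}w^ln^{l-1}.$$

Part (a) is immediate.

Suppose that $p,w$ are integers and

$$u=\mathcal U(1/n)+O(\eta\varepsilon),\qquad (u_l)\in\Lambda,\qquad u_0=1,\qquad u_l=O(H). \tag{15}$$

Expanding in powers of $1/n$ gives

$$R\equiv\frac{G+o(1)}n\pmod 1,\qquad G=G_0+\sum_{l\text{ gap}}Du_lw^l,$$

where $G_0=D'\sum_\gamma Q_\gamma(p)m_\gamma^{-1}[t^{\langle\gamma\rangle}](D\mathcal U)^\beta$. The numbers $G_0$ and $Du_l$ are integers of size $O(H^{2\beta})=O(\sqrt w)$. So $G=o(n)$, and $G=0$ exactly when all of them vanish. Equivalently, $G=0$ exactly when the vector is sparse and is a zero of $Q$.

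*Proof of (b).* The terms with $i>k$ in (14) sum to $O(1/n)$. The integers nearest to $\tau_1,\dots,\tau_{k+1}$ are the values of an integer-valued polynomial of degree at most $k$. Inverting the Vandermonde matrix gives $(t_0,\dots,t_k)\in\Lambda$ with $t_l=un^l+O(\eta)$.

Put $u_0=t_0$ and $u_l=t_l-nt_{l-1}$. This vector lies in $\Lambda$ because $D$ divides $n$. We have $u_l=O(H)$ and $\mathcal U(1/n)=t_kn^{-k}$. Also $u_0=1$, since $u_0=1+O(\eta)$ and $Du_0\in\mathbb Z$. Thus (15) holds. The bound on $\|R\|$ forces $G=0$, so $p\in W$.

*Proof of (c).* Fix a nonnegative sparse zero of $Q$ and put $u=\mathcal U(1/n)$. Then $G=0$, so $\|R\|=o(1/n)$. Define

$$\theta_i=\sum_{0\le l\le k,\ l>k-i}u_ln^{k-i-l},\qquad \omega_j=\sum_{i\ge1}c_i\theta_ij^i,\qquad n_j=\tau_j-\omega_j .$$

By (14) and the definition of $\Lambda$, each $n_j$ is an integer. We have $\omega_0=0$ and $\omega_j=O(1/n)$. All $\theta_i$ are nonnegative and $\theta_{k+1}\ge1/n$, so $\omega_{j+1}-\omega_j\ge1/n$. By (5),

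$$\mathcal E(n_{j+1})-\mathcal E(n_j)=1-\frac{n(\omega_{j+1}-\omega_j)+O(1/n)}{6X}.$$

This gives (12). ∎

### 3.3. Constructing the two sets

The initial and final sets must refer to the same parameters. We store these in the velocity of the center of mass, whose position also serves as a clock. One parameter is a guess for $\pi$, which the motion will verify.

**Theorem B.** *For each r.e. set $W$ there are semialgebraic families $A_p,B_p$ of open sets of three-body states such that, for positive integers $p$, the following are equivalent: $p\in W$; $B_p$ is reachable from $A_p$; $B_p$ is reachable from $A_p$ in time exactly $1$.*

*Proof.* The substitution $(m,q,\dot q)\mapsto(c^2m,q,c\dot q)$ maps solutions to solutions and divides travel times by $c$. We define the sets for total mass $1$ and extend them by this symmetry. Travel times will be positive, so the last two statements are equivalent.

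Let $(w,u,\varpi)$ be the velocity of the center of mass. Let $\hat t$ be its third coordinate divided by $\varpi$, so that $d\hat t/dt=1$. The quantities of Sections 3.1 and 3.2 that depend only on $p,w,u$ are now conserved semialgebraic functions.

In both sets we require that $w$ exceed a large constant, that $H>2p$, and that $|u-1|<\eta$. We also require that $\varpi$ lie in a fixed rational open interval containing $\pi$, of length less than $1/(100J)$.

Next put $\chi=\operatorname{Im}Z_2/\operatorname{Re}Z_2$. In both sets we require $E_2<0$, $\operatorname{Re}Z_2>0$ and $|\chi|<n^{-1/3}$. Then the semialgebraic function

$$\hat\ell=\sum_{i=0}^{8k}\frac{(-1)^i\chi^{2i+1}}{2i+1}-\operatorname{Im}Z_2$$

equals $\ell_2+O(\varepsilon^5)$ modulo $2\pi$. By (3), the last two requirements hold on our orbits whenever $\|\varphi_2\|=O(n^{-2})$.

Subject to these common conditions, $A_p$ consists of the admissible states with

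$$|\hat t|<1,\qquad |X\hat\ell+2\varpi w|<\varepsilon/n,$$

and $B_p$ consists of the states with

$$\begin{gathered}\rho_1<2,\qquad Y>\tau_{J+1}-\eta,\qquad |\tau_{J+1}\hat\ell-2\varpi R|<1/n,\\ \big|\hat t\,a^{-3/2}-2\varpi(w+\tau_1+\dots+\tau_J+R)\big|<\eta.\end{gathered} \tag{16}$$

These sets are open and form semialgebraic families.

*Suppose a solution leads from $A_p$ to $B_p$*, and let it take $s_*$ years. Proposition 3.1 applies. With $\gamma=\varpi/\pi$, the clock conditions give

$$s_*=\gamma(w+\tau_1+\dots+\tau_J+R)+O(\eta). \tag{17}$$

Thus $|s_*-JX|<X/100$. The third condition in (16) gives

$$\tau_{J+1}(\varphi_2(s_*)-J)=\gamma R+\vartheta,\qquad|\vartheta|\le1/(6n).$$

In particular $s_*>s_J+1$, by item 2 of Proposition 3.1.

The second condition in (16), together with (5), now gives $\delta_0+\dots+\delta_J\ge J+1-O(H\varepsilon)$. No term exceeds $1+O(\varepsilon^4)$, so every term is $1+O(H\varepsilon)$. By item 3 and (5),

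$$\|s_j\|<\varepsilon^2\quad(0\le j\le J),\qquad Y_j=\tau_j+O(\eta)\quad(0\le j\le J+1).$$

For $1\le j\le J$, item 2 gives $Y_j=s_j-s_{j-1}+O(\varepsilon^3)$, and so $\|\tau_j\|=O(\eta)$. For the first and last parts of the journey it gives

$$s_0=\gamma w+O(\varepsilon/n),\qquad s_*-s_J=\gamma R+\vartheta+O(\eta/n^2). \tag{18}$$

Adding all the parts yields $s_*=\gamma(w+R)+\tau_1+\dots+\tau_J+O(\eta)$. Comparison with (17) shows that $\gamma=1+O(\eta\varepsilon)$.

The condition $\rho_1<2$ gives $\|s_*\|=O(\varepsilon^3)$, by (3) and item 1. Hence (18) implies

$$\|w\|=O(w\eta\varepsilon),\qquad \|R\|\le1/(6n)+o(1/n).$$

Replace $w$ by the nearest integer, and adjust $u$ to keep $X$ fixed. The relative changes in $w$, $n$ and $u$ are $O(\eta\varepsilon)$. Each $\tau_j$ changes by $O(\eta)$, and $R$ changes by $O(\eta/n^2)$ by Lemma 3.3(a). Part (b) of that lemma gives $p\in W$.

*Suppose $p\in W$.* Take a large integer $w$, take $u$ and $n_j$ from Lemma 3.3(c), and put $\varpi=\pi$. Apply Proposition 3.2 with $M_0=w$. Let the center of mass start at the origin with velocity $(w,u,\varpi)$. Since $X\varphi_2(0)=-w+O(\varepsilon^2)$, the initial state lies in $A_p$.

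Let $R_0$ be the integer nearest to $R$, and stop when $\varphi_1=M_J+R_0$. The planet is then at pericenter, so $\rho_1<2$. Moreover

$$Y=\tau_{J+1}+O(1/n),\qquad \tau_{J+1}(\varphi_2-J)=R+o(1/n),$$

$$s_*=w+\tau_1+\dots+\tau_J+R+O(1/n).$$

Since $n\eta=H\to\infty$, all the conditions in (16) hold for large $w$. ∎

Choosing $W$ non-recursive gives the statement in the introduction.

**Remark 3.4.** One can substitute the total mass for $p$ in these definitions. This gives a single pair of semialgebraic sets $A,B$ for which no algorithm decides, given an integer $M$, whether a system of total mass $M$ can move from $A$ to $B$.

## 4. Proof of Theorem A – undecidability for fixed masses

We now fix positive rational masses and consider a binary with a distant third body. The notation of Section 3 is no longer in force. The motion has five frequencies, and all five angles return when the slowest has made one turn only if four frequency ratios are nearly integers. Averaging in this regime is classical [Har68, Zha14]. We need it to arbitrary order and with semialgebraic coefficients.

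### 4.1. Obtaining a semialgebraic normal form

Put $M_1=m_0+m_1$, $M_2=M_1+m_2$, $\mu_1=m_0m_1/M_1$ and $\mu_2=M_1m_2/M_2$. Use the Jacobi vectors $r_1=q_1-q_0$ and $r_2=q_2-(m_0q_0+m_1q_1)/M_1$. Let $a_j,e_j,\ell_j$ be the semi-major axes, eccentricities and mean anomalies of their osculating ellipses, with central masses $M_j$. Put $\Lambda_j=\mu_j\sqrt{M_ja_j}$ and $G_j=\Lambda_j\sqrt{1-e_j^2}$. The Hamiltonian is

$$H=H_0-\sum_{l\ge2}\sigma_l\frac{|r_1|^l}{|r_2|^{l+1}}P_l(\cos\psi),\qquad H_0=-\sum_j\frac{\mu_j^3M_j^2}{2\Lambda_j^2}.$$

Here $\psi$ is the angle between $r_1$ and $r_2$, and the $P_l$ are Legendre polynomials. The $\sigma_l$ are bounded rational numbers with $\sigma_2=\mu_1m_2$.

Let $G$ be the length of the total angular momentum about the center of mass. Let $g_j$ be the arguments of the pericenters, measured from the common line of nodes. Let $h$ be the longitude of that line in the invariable plane.

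The pairs $(\Lambda_j,\ell_j)$, $(G_j,g_j)$ and $(G,h)$, together with one conserved pair, are canonical coordinates [Dep83, CP11]. They are valid when the ellipses are neither circular nor coplanar and the total angular momentum is not vertical. The Hamiltonian depends neither on $h$ nor on the conserved pair.

Make the linear canonical change to actions $I=(\Lambda_1,\Lambda_2,I_1,I_2,I_3)$ and angles $\phi=(\lambda_1,\lambda_2,\theta_1,\theta_2,\theta_3)$, where, for $j=1,2$,

$$I_j=\Lambda_j-G_j,\quad \lambda_j=\ell_j+g_j+h,\quad \theta_j=-g_j-h,\qquad I_3=G_1+G_2-G,\quad\theta_3=-h.$$

The mutual inclination $\iota$ satisfies

$$\sin^2(\iota/2)=\frac{I_3(2G_1+2G_2-I_3)}{4G_1G_2}.$$

Put $y=\sqrt{\Lambda_2}$. Let $\mathcal D_c$ be the region where $\Lambda_1$, $yI_1$, $I_2/y$ and $yI_3$ all lie in $(1/c,c)$. Statements below hold for each fixed $c$ when $y$ is large.

Write $f\in\mathcal O^m$ if $f$ and all its iterated derivatives with respect to the angles and the logarithms of the actions are $O(y^{-m})$. Call $f$ *elementary* if it is a trigonometric polynomial in $\phi$ whose coefficients are smooth semialgebraic functions of $I$. Let $\mathcal S^m$ consist of those $f\in\mathcal O^m$ that are elementary modulo $\mathcal O^{m'}$ for every $m'$. Every action is at least $1/(cy)$, so

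$$\mathcal S^m\mathcal S^{m'}\subset\mathcal S^{m+m'},\qquad\{\mathcal S^m,\mathcal S^{m'}\}\subset\mathcal S^{m+m'-1}. \tag{19}$$

Finally, put $x_1=I_1/\Lambda_1$, $x_2=I_2/\Lambda_2$, $x_3=I_3/\Lambda_1$ and $\Gamma=\sigma_2a_1^2/(4a_2^3)$. The function $\Gamma$ is a positive rational multiple of $\Lambda_1^4\Lambda_2^{-6}$. Define

$$K_0=-\Gamma\big(1+3x_1+3x_2-3x_3-\tfrac32x_1^2+6x_2^2+\tfrac32x_3^2+9x_1x_2-12x_1x_3-9x_2x_3\big).$$

Its derivatives $\nu_j=\partial K_0/\partial I_j$ are

$$\begin{aligned}\nu_1&=-(3\Gamma/\Lambda_1)(1-x_1+3x_2-4x_3),\\ \nu_2&=-(3\Gamma/\Lambda_2)(1+3x_1+4x_2-3x_3),\\ \nu_3&=(3\Gamma/\Lambda_1)(1+4x_1+3x_2-x_3).\end{aligned} \tag{20}$$

**Proposition 4.1.** *For every integer $m\ge15$ there are canonical coordinates $(\tilde I,\tilde\phi)$, with each action changed by a factor $1+O(1/y)$, in which*

$$H=\mathcal H(\tilde I)+\mathcal O^m,\qquad \mathcal H-H_0-K_0\in\mathcal O^{15},$$

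*where $\mathcal H$ is semialgebraic. There are continuous semialgebraic functions $\hat I,\hat z_1,\dots,\hat z_5$ of the state with $\hat I=\tilde I+O(y^{-m})$ and $\hat z_j=\exp(i\tilde\phi_j)+O(y^{-m})$.*

*Proof.* The function $(H-H_0)/\Gamma$ is analytic in the angles and in the small quantities $a_1/a_2\in\mathcal S^4$, $e_j\in\mathcal S^{1/2}$ and $\sin^2(\iota/2)\in\mathcal S^1$. By Kepler's equation, its Taylor coefficients in these quantities are trigonometric polynomials with rational coefficients. Thus $H-H_0\in\mathcal S^{12}$, and the terms with $l\ge3$ sum to an element of $\mathcal S^{16}$.

The average of the term $l=2$ over $\lambda_1,\lambda_2$ is the standard quadrupole Hamiltonian [Har68]

$$-\frac{\Gamma}{2(1-e_2^2)^{3/2}}\Big[(2+3e_1^2)\big(1-\tfrac32\sin^2\iota\big)+\tfrac{15}2e_1^2\sin^2\iota\,\cos2g_1\Big].$$

Substitute $1-e_j^2=(1-x_j)^2$ and $\cos\iota=1-x_3/(1-x_1)+\mathcal S^3$. The result is

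$$K_0+K_1(I)\cos(2\theta_1-2\theta_3)+\mathcal S^{15},\qquad K_1\in\mathcal S^{14}. \tag{21}$$

We change coordinates by time-one flows of elementary Hamiltonians $\chi\in\mathcal S^j$ with $j\ge2$, independent of $h$. In angles and logarithmic actions, such a vector field and all its derivatives are $O(1/y)$. Its flow therefore preserves each $\mathcal O^{m'}$. By Taylor's formula along the flow and (19), it also preserves each $\mathcal S^{m'}$.

*Removing $\lambda_1,\lambda_2$.* Suppose $H=H_0+K+F$, where $K\in\mathcal S^{12}$ is independent of these angles and $F\in\mathcal S^j$ with $j\ge12$. Approximate $F$ modulo $\mathcal O^{j+5}$ by an elementary function independent of $h$, and add its average to $K$.

The two frequencies of $H_0$ have orders $1$ and $y^{-6}$. Each of the finitely many remaining harmonics therefore has a divisor whose reciprocal lies in $\mathcal S^{-6}$. Some $\chi\in\mathcal S^{j-6}$ removes them all. By (19), the new remainder lies in $\mathcal S^{j+5}$. After finitely many steps the remainder is in $\mathcal O^m$, and $K$ has the form (21).

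*Removing $\theta_1,\theta_2,\theta_3$.* We now use Hamiltonians independent of $\lambda_1,\lambda_2$, which commute with $H_0$. Since nothing depends on $h$, every harmonic $k\cdot\theta$ has $k_1+k_2+k_3=0$.

If $k_1\ne k_3$, then (20) gives $|k\cdot\nu|\asymp y^{-12}$. For any other nonzero harmonic, $k_1=k_3\ne0$. Then $|k\cdot\nu|\asymp y^{-13}$, because

$$\nu_1+\nu_3=(3\Gamma/\Lambda_1)(5x_1+3x_3)\asymp y^{-13},\qquad \nu_2=O(y^{-14}).$$

The cosine in (21) is of the first kind. It is removed by some $\chi\in\mathcal S^2$, which leaves $K=K_0+\mathcal S^{15}$.

Suppose then that $K=K_0+K'(I)+F$, with $K'\in\mathcal S^{15}$, $F\in\mathcal S^j$ and $j\ge15$. Approximate $F$ by an elementary function and add its average to $K'$. Remove the other harmonics, using the divisors $k\cdot\nu$, by some $\chi\in\mathcal S^{j-13}$. By (19), the new remainder lies in $\mathcal S^{j+1}$. Finitely many steps give the normal form.

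The functions $\tilde I$ and $\exp(i\tilde\phi_j)$ are elementary up to any prescribed error. The actions and the functions $\exp(i\theta_j)$ are semialgebraic in the state. Finally, if $\xi_j$ is the eccentric anomaly, then

$$\exp(i\lambda_j)=\exp(-i\theta_j)\exp(i\xi_j)\exp(-ie_j\sin\xi_j).$$

The first two factors are semialgebraic. Since $e_j=O(y^{-1/2})$, a Taylor polynomial approximates the third to any prescribed order. ∎

### 4.2. Prescribing the frequencies

Let $\Omega=(\Omega_1,\dots,\Omega_5)=\nabla\mathcal H$ and $\omega=-\Omega_4\asymp y^{-14}$. Put

$$\mathcal N=(\Omega_1,\ \Omega_2,\ -\Omega_3,\ \Omega_3+\Omega_5)/\omega .$$

Then $\Omega/\omega\in\mathbb Z^5$ exactly when $\mathcal N\in\mathbb Z^4$.

**Lemma 4.2.** *There are $f_1,\dots,f_4\in\mathbb Q[n]$, independent of $m$ and with $f_4(n)=n$, such that the following holds for every sufficiently large $C_0$. If $n\ge C_0$ and $|N_j-f_j(n)|\le n/C_0$ for all $j$, then $N=\mathcal N(I)$ for some $I\in\mathcal D_{10}$ with $y=n+O(1)$.*

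*Proof.* For $|t_j|\le1/100$, take

$$\Lambda_1=1,\qquad\Lambda_2=n^2(1+t_0/n),\qquad x_j=(\tfrac18+t_j)/n\quad(j=1,2,3).$$

By (20) and Proposition 4.1, there are positive rational numbers $c_1,c_2$ such that

$$\begin{aligned}\mathcal N_1&=c_1\big(n^{14}-\tfrac12n^{13}\big)+c_1n^{13}\big(7t_0-3t_1-4t_2+3t_3+O(1/n)\big),\\ \mathcal N_2&=c_2\big(n^8-\tfrac12n^7\big)+c_2n^7\big(4t_0-3t_1-4t_2+3t_3+O(1/n)\big),\\ \mathcal N_3&=\big(n^2-\tfrac34n\big)+n\big(t_0-4t_1-t_2-t_3+O(1/n)\big),\\ \mathcal N_4&=n+n\big(5t_1+3t_3+O(1/n)\big).\end{aligned}$$

Let $f_j$ be the first summand on the $j$th line. The four linear forms in $t$ have determinant $-12$. Hence $\mathcal N=N$ is equivalent to an equation $t=\Psi(t)$, where $\Psi$ is continuous and of size $O(1/C_0)$. Brouwer's theorem gives a solution in the cube. ∎

### 4.3. Constructing the two sets

**Theorem A.** *Fix three positive rational masses and an integer polynomial $P(p,X_1,\dots,X_4)$. There are semialgebraic families $A_p,B_p$ of open sets in the phase space of these masses such that, for positive integers $p$, the set $B_p$ is reachable from $A_p$ if and only if $P(p,\cdot)$ has a zero in $\mathbb N^4$. By (D2), reachability is therefore undecidable.*

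*Proof.* Let $q$ be a common denominator of the coefficients of the $f_j$. Let $C_0$ be a large integer, chosen below. For $N\in\mathbb R^4$ and $\varrho\in\{0,\dots,q-1\}^3$, put

$$X_j=q\,(N_j-f_j(N_4))+\varrho_j\quad(j\le3),\qquad X_4=N_4-C_0(1+p+X_1+X_2+X_3).$$

Call $N$ *accepted* if, for some $\varrho$, all $X_j>-1/2$ and $|P(p,X)|<1/2$.

The $X_j$ and $P(p,X)$ are integer polynomials in $N,p,C_0$. We shall only use $N=O(y^{14})$ and $C_0p<2y$. There is thus an integer $\gamma>0$, independent of $C_0$ and $p$, such that changing $N$ by at most $y^{-\gamma}$ changes each of these polynomials by less than $1/4$ for large $y$.

Apply Proposition 4.1 with $m=\gamma+60$. Then choose $C_0$ so large that Lemma 4.2 holds and all our estimates are valid for $y>C_0/4$.

For solutions starting in $\mathcal D_{20}$ and for $|t|\le y^{15}$, Hamilton's equations give

$$\tilde I(t)=\tilde I(0)+O(y^{15-m}),\qquad \tilde\phi(t)=\tilde\phi(0)+t\,\Omega(\tilde I(0))+O(y^{30-m}). \tag{22}$$

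Indeed, the first estimate keeps the solution in $\mathcal D_{40}$, where $\Omega$ has bounded derivatives.

In both sets we require $I\in\mathcal D_{20}$, $y>C_0p/2$, and a non-vertical total angular momentum. We also require that the center of mass have positive vertical velocity. Its height divided by that velocity is a clock $\hat t$. The last common condition is

$$|\hat z_j-1|<y^{-\gamma-20}\qquad(1\le j\le5).$$

For $A_p$ we add $|\hat t|<1$. For $B_p$ we add that $6<\omega(\hat I)\hat t<7$ and that $\mathcal N(\hat I)$ is accepted. These sets are open and form semialgebraic families.

*Suppose a solution leads from $A_p$ to $B_p$ in time $T$.* Evaluate $y$ and $\Omega$ at its final state. The clock conditions give $5<\omega T<8$, so $T=O(y^{14})$. Apply (22) backward from the final state. The conditions on the $\hat z_j$ give

$$T\Omega\in2\pi\mathbb Z^5+O(y^{-\gamma-20}).$$

The fourth component gives $\omega T=2\pi+O(y^{-\gamma-20})$. Dividing, we find that $\mathcal N(\hat I)$ lies within $O(y^{-\gamma-6})$ of an integer point $N$. For some $\varrho$, the corresponding integers satisfy $X_j>-3/4$ and $|P(p,X)|<3/4$. They form a zero of $P(p,\cdot)$ in $\mathbb N^4$.

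*Suppose $X\in\mathbb N^4$ is a zero of $P(p,\cdot)$.* Put

$$N_4=n=X_4+C_0(1+p+X_1+X_2+X_3).$$

For $j\le3$, choose $\varrho_j$ so that $N_j=f_j(n)+(X_j-\varrho_j)/q$ is an integer. Then $|N_j-f_j(n)|\le1+X_j\le n/C_0$. Lemma 4.2 gives $\tilde I\in\mathcal D_{10}$ with $\mathcal N(\tilde I)=N$.

Start with these actions, with $\tilde\phi=0$, with horizontal total angular momentum, and with the center of mass rising from the origin. This state lies in $A_p$. At time $T=2\pi/\omega$ we have $T\Omega\in2\pi\mathbb Z^5$. By (22) and the choice of $\gamma$, the solution is then in $B_p$. ∎

## 5. Proof of Theorem C – reachability for two bodies is decidable

**Theorem C.** *There is an algorithm that, given semialgebraic sets $A,B$ of two-body states, decides whether $B$ is reachable from $A$.*

*Proof.* Normalize the total mass to $1$ by the semialgebraic scaling of Section 3.3. The center of mass moves uniformly, and $r=q_1-q_0$ follows Kepler motion. Introduce a new time $s$ by $dt=\rho\,ds$. In the notation of Section 2.2,

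$$r''=2Er-K,\qquad \rho''=2E\rho+1,\qquad t'=\rho,\qquad \dot r=r'/\rho.$$

Here $E$ and $K$ are constant. These equations describe the solution up to the first zero of $\rho$, which is a collision. We treat each sign of $E$ separately.

If $E=0$, then $r,\rho,t$ are polynomials in $s$. Reachability, including the absence of a collision, is a first-order sentence over $\mathbb R$.

If $E>0$, put $x=\sqrt{2E}\,s$. The final state is a semialgebraic function of the initial state and $(x,\exp x)$. The distance $\rho$ depends on $x$ only through $\exp x$. Absence of a collision is therefore a semialgebraic condition, obtained by quantifying over the interval $[1,\exp x]$.

If $E<0$, put $x=\sqrt{-2E}\,s$. The final state is a semialgebraic function of the initial state and $(x,\cos x,\sin x)$. Now $\rho$ depends on $x$ only through the point $(\cos x,\sin x)$, and it must be positive on the arc that this point has traversed. If $x\ge2\pi$, the arc is the whole circle. Otherwise it runs counterclockwise from $(1,0)$ to $(\cos x,\sin x)$. For $x\ge0$, the condition $x<2\pi$ is equivalent to

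$$x<6\quad\text{or}\quad(x<7\text{ and }\sin x<0).$$

So absence of a collision is again semialgebraic.

In the last two cases, eliminate all variables except $x\ge0$ by Tarski's theorem, treating $\exp x$, $\cos x$ and $\sin x$ as parameters. The resulting sentences are decidable by (D3). ∎

## References

- [Ale81] V. M. Alekseev. Final motions in the three-body problem and symbolic dynamics. *Russian Math. Surveys* 36(4), 1981.
- [AMW08] M. Achatz, S. McCallum, V. Weispfenning. Deciding polynomial-exponential problems. *ISSAC 2008*.
- [BM00] S. Bolotin, R. S. MacKay. Periodic and chaotic trajectories of the second species for the $n$-centre problem. *Celestial Mech. Dynam. Astronom.* 77, 2000.
- [BN13] S. Bolotin, P. Negrini. Variational approach to second species periodic solutions of Poincaré of the 3 body problem. arXiv:1104.2288.
- [CMP24] R. Cardona, E. Miranda, D. Peralta-Salas. Towards a fluid computer. arXiv:2405.20999.
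- [CP11] L. Chierchia, G. Pinzari. Deprit's reduction of the nodes revisited. *Celestial Mech. Dynam. Astronom.* 109, 2011.
- [CX23] R. Chen, B. Xia. Deciding first-order formulas involving univariate mixed trigonometric-polynomials. *ISSAC 2023*.
- [Dep83] A. Deprit. Elimination of the nodes in problems of $n$ bodies. *Celestial Mech.* 30, 1983.
- [DM26] I. Doron-Arad, E. Mossel. The three-body problem is computationally hard. arXiv:2612.22767.
- [GMP25] Á. González-Prieto, E. Miranda, D. Peralta-Salas. Universality in computable dynamical systems: old and new. arXiv:2507.10725.
- [GZB09] D. S. Graça, N. Zhong, J. Buescu. Computability, noncomputability and undecidability of maximal intervals of IVPs. *Trans. Amer. Math. Soc.* 361, 2009.
- [Har68] R. S. Harrington. Dynamical evolution of triple stars. *Astronom. J.* 73, 1968.
- [Mat93] Yu. Matiyasevich. *Hilbert's Tenth Problem*. MIT Press, 1993.
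- [MiR25] E. Miranda, I. Ramos. Two-dimensional billiards are Turing complete. arXiv:2512.19156.
- [Moo90] C. Moore. Unpredictability and undecidability in dynamical systems. *Phys. Rev. Lett.* 64, 1990.
- [MR75] Yu. Matiyasevich, J. Robinson. Reduction of an arbitrary Diophantine equation to one in 13 unknowns. *Acta Arith.* 27, 1975.
- [Ric68] D. Richardson. Some undecidable problems involving elementary functions of a real variable. *J. Symbolic Logic* 33, 1968.
- [RT93] J. Reif, S. Tate. The complexity of $N$-body simulation. *ICALP 1993*.
- [SX26] Sun and Xie. Preprint, 2026, Theorem 1.1 and Proposition 9.4. Cited through arXiv:2612.50358. The companion result with five integer unknowns is quoted in arXiv:2610.20691.
- [VMGC03] G. B. Valsecchi, A. Milani, G. F. Gronchi, S. R. Chesley. Resonant returns to close approaches: analytical theory. *Astron. Astrophys.* 408, 2003.
- [VP17] N. N. Vasiliev, D. A. Pavlov. The computational complexity of the initial value problem for the three body problem. arXiv:1704.08762.
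- [Wol02] S. Wolfram. *A New Kind of Science*. Wolfram Media, 2002.
- [Zha14] L. Zhao. Quasi-periodic solutions of the spatial lunar three-body problem. *Celestial Mech. Dynam. Astronom.* 119, 2014.
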